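\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}

\title[Intermediate Ricci curvature and finiteness]{Intermediate Ricci curvature and finiteness of topological types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the finiteness theorem of Grove, Petersen and Wu from a lower bound on sectional curvature to a lower bound on sums of two sectional curvatures. We also show that an open manifold with $\Ric_2\geq 0$ and Euclidean volume growth is diffeomorphic to $\RR^n$, which answers a question of Reiser and Zarei. Both results come from using monotonicity for the Green's function to construct strictly $k$-convex functions, on balls of a definite size, under a lower bound for $\Ric_k$.
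\end{abstract}

\maketitle

\section{Introduction}

Lower bounds for sectional curvature and volume, together with an upper bound for diameter, allow only finitely many topological types, \cite{GP}, \cite{GPW}. With Ricci curvature in place of sectional curvature, finiteness of homotopy types survives in dimension three, \cite{Z}, and fails in dimension four, \cite{P}. We will show that, in every dimension, it is enough to bound sums of two sectional curvatures. This is the case $k=2$ of a result about all of the curvatures that lie between sectional and Ricci.

\subsection{Convex neighborhoods}

Throughout, $M^n$ is a complete connected manifold, $n\geq 3$, and $1\leq k\leq n-1$. We write $\Ric_k\geq a$ if
\begin{equation}
 \sum_{i=1}^k \sec(\nu,e_i)\geq a \qquad\text{for all orthonormal } \nu,e_1,\dots,e_k\,.
\end{equation}
A smooth function $f$ is \emph{$k$-convex} at $x$ if the trace $\Tr_P\Hess_f$ is nonnegative for every $k$-plane $P\subset T_xM$. It is \emph{strictly $k$-convex} if these traces are positive, and then a critical point has index at most $k-1$.

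Our main theorem puts each small ball inside a sublevel set of such a function, with a loss of scale that is independent of the manifold.

\begin{Thm}\label{t:local}
Given $n$ and $v>0$, there are $r_0>0$ and $C$ with the following property. If $\Ric_k\geq -k$, $\Vol(B_1(p))\geq v$ and $0<r\leq r_0$, then there is a compact domain $\Omega$ with smooth boundary so that
\begin{equation}
 B_r(p)\subset\Omega\subset B_{Cr}(p)\,,
\end{equation}
and $\Omega$ carries a strictly $k$-convex Morse function whose maximum set is the regular level set $\partial\Omega$. If $k\leq 2$, then $\Omega$ is diffeomorphic to the closed unit ball in $\RR^n$.
\end{Thm}

In particular, $H_i(B_r(p))\to H_i(B_{Cr}(p))$ is zero for all $i\geq k$ and all coefficients. It also follows that $B_{r_0}(p)$ contains no closed minimal submanifold of dimension at least $k$, in analogy with Cheeger's lower bound for the length of a closed geodesic, \cite{Ch}.

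For $k=1$, convex neighborhoods of a definite size come from a construction of Perelman and Kapovitch that averages distance functions; see \cite{K}. That construction, like the argument in \cite{GP}, rests on Toponogov's theorem, which is not available when $k\geq 2$.

\subsection{Finiteness}

When $k=2$, Theorem \ref{t:local} says that $B_r(p)$ is contractible inside $B_{Cr}(p)$. This has the following consequence.

\begin{Cor}\label{c:finite}
Given $n$, $v>0$ and $D$, the closed $n$-manifolds with
\begin{equation}
 \Ric_2\geq -2\,,\qquad \Vol\geq v\,,\qquad \operatorname{diam}\leq D
\end{equation}
fall into finitely many homotopy types. They fall into finitely many homeomorphism types if $n\geq 4$, and into finitely many diffeomorphism types if $n\geq 5$.
\end{Cor}

The sectional curvatures in this class have no common lower bound, and the corollary is false for $\Ric_3$ in dimension four; see Section \ref{s:examples}.

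\subsection{Euclidean volume growth}

The same construction can be carried out at infinity.

\begin{Thm}\label{t:global}
If $M$ has $\Ric_k\geq 0$ and Euclidean volume growth, then it carries a strictly $k$-convex Morse function that is proper and bounded below. Hence $M$ has the homotopy type of a CW complex of dimension at most $k-1$. If $k\leq 2$, then $M$ is diffeomorphic to $\RR^n$.
\end{Thm}

The case $k=1$ is due to Marenich and Toponogov, \cite{MT}. Shen, \cite{Sh}, obtained the bound $k-1$ for the cells under the strict inequality $\Ric_k>0$ and a properness assumption on the Busemann function; cf. \cite{Wu}.

The closest earlier work is that of Reiser and Zarei, \cite{RZ}, who prove local and global topological restrictions under lower bounds for $\Ric_k$ and volume. They point out that degree $k$ is left open in both their local and their global theorem. They also ask, in Question 1.4, whether $\Ric_2\geq 0$ and Euclidean volume growth force contractibility; this was known for $n=3$, \cite{Z}. Theorems \ref{t:local} and \ref{t:global} cover degree $k$ and answer the question affirmatively in all dimensions.

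\subsection{Umbilic level sets}

We start from an idea of Colding and Minicozzi, \cite{CM}, which builds on \cite{C}. Let $u^{2-n}$ be a Green's function. Their monotonicity formulas bound a scale-invariant integral of the trace-free Hessian of $u^2$. Consequently, at most scales, the level sets of $u$ are on average umbilic and equidistant, like the spheres in a cone.

An integral estimate does not make any one level set convex. However, the failure of $k$-convexity is always witnessed by a compact set $S$ that is minimal in a weak sense. A lower bound for $\Ric_k$ keeps the level sets of the distance to $S$ far from round, since $k$ of their principal curvatures have an almost nonpositive sum. Their mean curvature at distance $t$ is then at most about $(n-2)/t$, against $(n-1)/t$ for the level sets of $u$. We use the monotonicity formula to make the two families touch, and the maximum principle then rules out $S$.

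\section{The Green's function and conical scales}

In this section we find scales where $|\nabla u|$ is nearly constant. Only the Ricci lower bound is needed for this. Estimates of this kind go back to \cite{ChC}; we obtain them directly from the monotonicity formula.

\vskip2mm
Until Section \ref{s:examples}, we are in one of two situations:
\begin{itemize}
\item[(L)] $\Ric_k\geq -k$ and $\Vol(B_1(p))\geq v$. Here we set $\kappa=1$.
\item[(E)] $\Ric_k\geq 0$ and $\Vol(B_r(p))\geq v\,r^n$ for all $r$. Here we set $\kappa=0$.
\end{itemize}
Averaging over $k$-element subsets shows that $\Ric_m\geq -m\,\kappa^2$ for $k\leq m\leq n-1$. Constants depend only on $n$ and $v$ unless we say otherwise.

\subsection{The Green's function}

In case (E), let $G$ be the minimal positive Green's function with pole $p$, and put $\ell=\infty$. In case (L), volume comparison and \cite{SC} give $\ell=\ell(n,v)\in(0,1/4)$ so that $B_{4\ell}(p)\neq M$ and functions supported in $B_{2\ell}(p)$ satisfy a Euclidean-type Sobolev inequality with constant $C(n,v)$. In that case $G$ is the Dirichlet Green's function of $B_{2\ell}(p)$.

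Let $d$ be the distance to $p$, and normalize $G$ to be asymptotic to $d^{2-n}$ at $p$. Set
\begin{equation}
 u=G^{\frac{1}{2-n}}\,,\qquad u(p)=0\,.
\end{equation}
We regard $u$ as a function on $B_\ell(p)$ only. There is $\Lambda\geq 1$ so that, on this ball,
\begin{equation}\label{e:std}
 \frac{d}{\Lambda}\leq u\leq \Lambda\, d\,,\qquad |\nabla u|\leq\Lambda\,,\qquad
 \frac{r^n}{\Lambda}\leq \Vol(B_r(x))\leq \Lambda\, r^n \quad\text{for } r\leq\ell\,.
\end{equation}
These estimates are standard.\footnote{The lower bound for $G$ is Laplacian comparison. The upper bound is in \cite{LY} in case (E). In case (L), the Sobolev inequality gives $\Vol(G>t)\leq C\,t^{-n/(n-2)}$, and the Harnack inequality and the lower volume bound turn this into $G\leq C\,d^{2-n}$. The gradient bound is then the estimate of \cite{CY}.}
For $r<\ell/\Lambda$, the set $\{u\leq r\}$ is compact and $u$ takes the value $r$. Since $G$ is harmonic away from $p$ and has the Euclidean flux, the co-area formula gives
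\begin{equation}\label{e:flux}
 \Delta u=(n-1)\,\frac{|\nabla u|^2}{u}\,,\qquad \int_{u\leq r}|\nabla u|^2=\omega_n\,r^n\,,
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. Summing \eqref{e:std} over dyadic shells, we also have $\int_{u\leq r}u^a\leq C\,r^{n+a}$ for $a=\pm(n-2)$.

\subsection{The monotonicity formula}

Let $B=\Hess_{u^2}-2\,|\nabla u|^2 g$ be the trace-free Hessian of $u^2$. We will use two identities from \cite{C} and \cite{CM}, which hold away from $p$ with no curvature assumption:
\begin{align}
 u\,\nabla|\nabla u|^2&=B(\nabla u)\,,\label{e:grad}\\
 \Delta\left(u^{2-n}\,|\nabla u|^2\right)&=\frac12\,u^{-n}\,|B|^2+2\,u^{2-n}\,\Ric(\nabla u,\nabla u)\,.\label{e:bochner}
\end{align}
If $A(r)=r^{1-n}\int_{u=r}|\nabla u|^3$, then the integral of \eqref{e:bochner} between two level sets is the change in $rA'+(2-n)A$. This is the second monotonicity formula of \cite{CM} with $\beta=2$. The next lemma is an averaged form of it that tolerates negative curvature.

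\begin{Lem}\label{l:mono}
There is $C_1$ so that
\begin{equation}
 \int_{0<u<\ell/(4\Lambda)}u^{-n}\,|B|^2\leq C_1\,.
\end{equation}
\end{Lem}

\begin{proof}
Given $0<r_1<r_2<\ell/(4\Lambda)$, choose a cutoff $0\leq\chi\leq 1$ that is one on $[r_1,r_2]$, is supported in $[r_1/2,2r_2]$, and has $t\,|\chi'|+t^2\,|\chi''|\leq C$. By \eqref{e:std} and \eqref{e:flux}, we have $|\Delta\chi(u)|\leq C\,u^{-2}$. Moreover, $\Delta \chi(u)$ is supported in the shells $\{r_1/2\leq u\leq r_1\}$ and $\{r_2\leq u\leq 2r_2\}$, and the integral of $u^{-n}$ over each of these is at most $C$. Multiply \eqref{e:bochner} by $\chi(u)$ and integrate by parts twice to get
\begin{equation}
 \frac12\int\chi(u)\,u^{-n}\,|B|^2\leq \int u^{2-n}\,|\nabla u|^2\,\Delta\chi(u)+C\,\kappa^2\int_{u\leq 2r_2}u^{2-n}\leq C+C\,\kappa^2\,r_2^2\,.
\end{equation}
Since $\kappa\, r_2\leq 1$, the bound does not depend on $r_1$ or $r_2$.
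\end{proof}

\subsection{Conical scales}

For $0<\delta\leq 1/(4\Lambda)$, we call a scale $\rho>0$ \emph{$\delta$-conical} if
\begin{equation}
 \rho\leq\delta^2\,\ell\qquad\text{and}\qquad\int_{\delta\rho<u<\rho/\delta}u^{-n}\,|B|^2\leq\delta\,.
\end{equation}
In both (L) and (E), such a scale has $\kappa\rho\leq\delta^2$.

\begin{Lem}\label{l:conical}
There is $c_*=c_*(n,v)>0$ with the following property. Given $L\geq 1$ and $\eta>0$, there is $\delta=\delta(n,v,L,\eta)$ so that, for each $\delta$-conical scale $\rho$, some $c\in[c_*,\Lambda]$ satisfies
\begin{align}
 &\int_{u\leq L\rho}\left|\,c^{-2}\,|\nabla u|^2-1\right|\leq\eta\,\rho^n\,,\label{e:L1}\\
 &|\nabla u|\leq(1+\eta)\,c\qquad\text{on }\{\rho/2\leq u\leq L\rho\}\,.\label{e:sup}
\end{align}
\end{Lem}

\begin{proof}
Set $Q=|\nabla u|^2$ and $R=3\Lambda L\rho$. For small $\delta$, we have $R<\ell$ and $u<\rho/\delta$ on $B_R(p)$. Let $c^2$ be the average of $Q$ over $B_R(p)$. Then $c\leq\Lambda$. Since $B_R(p)$ contains $\{u<R/\Lambda\}$, equations \eqref{e:std} and \eqref{e:flux} give $c^2\geq\omega_n\,\Lambda^{-n-1}\equiv c_*^2$.

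Below, $C_L$ may depend on $L$ as well. By \eqref{e:grad}, we have $|\nabla Q|\leq\Lambda\,|B|/u$. Apply the Cauchy--Schwarz inequality separately on $\{u\leq\delta\rho\}$, where we use Lemma \ref{l:mono}, and on the rest of the ball, where we use that $\rho$ is conical. This gives
\begin{equation}
 \int_{B_R(p)}|\nabla Q|\leq C\,(\delta\rho)^{n-1}+C\,\delta^{1/2}\,R^{n-1}\,.
\end{equation}
As $Q$ is bounded and smooth away from $p$, it lies in $W^{1,1}(B_R(p))$. The Poincar\'e inequality, \cite{Bu}, now yields
\begin{equation}\label{e:poinc}
 \int_{B_R(p)}|Q-c^2|\leq C_L\,\delta^{1/2}\,\rho^n\,.
\end{equation}
This implies \eqref{e:L1} for small $\delta$.

Suppose next that $\rho/2\leq u(y)\leq L\rho$. On the ball of radius $\rho/(8\Lambda)$ about $y$, we have $\rho/4\leq u\leq 2L\rho$, so this ball lies in $B_R(p)\setminus\{p\}$. Because $u^{2-n}$ is harmonic, \eqref{e:bochner} gives
\begin{equation}
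 \Delta\left(u^{2-n}\,(Q-c^2)\right)\geq -C\,\kappa^2\,\rho^{2-n}
\end{equation}
there. The mean value inequality for subsolutions, \cite{SC}, together with \eqref{e:std} and \eqref{e:poinc}, bounds $Q(y)-c^2$ from above by $C_L\,(\delta^{1/2}+\kappa^2\rho^2)$. This gives \eqref{e:sup} for small $\delta$.
\end{proof}

\section{Minimal sets}\label{s:minimal}

We next identify the obstruction to finding $k$-convex functions, and show that it vanishes at conical scales.

\vskip2mm
A compact set $S\subset M$ is \emph{$k$-minimal at} $x\in S$ if the following holds: whenever $h$ is smooth near $x$ and $h|_S$ has a local maximum at $x$, some $k$-plane $P\subset T_xM$ has $\Tr_P\Hess_h\leq 0$. This notion is due to White, \cite{W}. A closed minimal $k$-dimensional submanifold is an example, but no regularity of $S$ is assumed.

\subsection{The obstruction to convexity}

The first lemma holds on any Riemannian manifold. It is a version of the hulls and cores of \cite{HL} and of the minimal kernels of \cite{ST}.

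\begin{Lem}\label{l:hull}
Let $E\subset K\subset M$ be compact, where $E$ may be empty. There is a compact set $S$ with $E\subset S\subset K$ so that:
\begin{enumerate}
\item $S$ is $k$-minimal at each point of $S\setminus E$.
\item For each compact $T\subset K\setminus S$, there is a smooth $f\geq 0$ on $M$ that vanishes on $E$, is $k$-convex on $K$, and is positive and strictly $k$-convex on $T$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal{C}$ be the convex cone of smooth functions $f\geq 0$ that vanish on $E$ and are $k$-convex at each point of $K$. Let $S$ consist of the $x\in K$ where no member of $\mathcal{C}$ is both positive and strictly $k$-convex. This set is compact and contains $E$. Claim (2) follows by covering $T$ and taking a finite sum.

If (1) fails at $x\in S\setminus E$, then there is a function $h$ that is strictly $k$-convex at $x$ and whose restriction to $S$ has a local maximum there. For small $r$, replace $h$ by
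\begin{equation}
 h-h(x)-d(x,\cdot)^4+r^4/2\,.
\end{equation}
Then $h(x)>0$, the function $h$ is smooth and strictly $k$-convex on $\overline{B_{2r}(x)}$, and this ball misses $E$. Moreover, $h<0$ at the points of $S$ in $\overline{B_{2r}(x)}\setminus B_r(x)$. Thus the compact set
\begin{equation}
 T=K\cap\left(\overline{B_{2r}(x)}\setminus B_r(x)\right)\cap\{h\geq 0\}
\end{equation}
is disjoint from $S$. Let $f$ be the function that (2) provides for $T$.

Choose a smooth convex $\chi$ that vanishes on $(-\infty,0]$ and has $\chi'>0$ on $(0,\infty)$. Choose also a cutoff $\zeta\geq 0$ supported in $B_{2r}(x)$ and equal to one on $B_r(x)$. Since
\begin{equation}
 \Hess_{\chi(h)}=\chi'\,\Hess_h+\chi''\,dh\otimes dh\,,
\end{equation}
the function $\zeta\,\chi(h)$ is $k$-convex on $K\setminus T$, and it is positive and strictly $k$-convex at $x$. Adding a large multiple of $f$ gives a member of $\mathcal{C}$ with the same two properties at $x$. This contradicts $x\in S$.
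\end{proof}

\subsection{The distance to a minimal set}

Let $d_S$ be the distance to $S$. The next lemma improves the constant in the Laplacian comparison theorem from $n-1$ to $n-2$. It is where the bound on $\Ric_k$ is used; compare the focal radius estimates of \cite{GW} for smooth submanifolds.

\begin{Lem}\label{l:comp}
Suppose that $\Ric_k\geq -k\,\kappa^2$ for some $\kappa\geq 0$, that $S$ is compact, and that $y\notin S$. Let $x\in S$ be a closest point to $y$, set $t=d(x,y)$, and assume that $S$ is $k$-minimal at $x$. If $\phi$ is smooth near $y$ and $\phi-d_S$ has a local maximum at $y$, then
\begin{equation}
 |\nabla\phi|(y)=1\qquad\text{and}\qquad\Delta\phi(y)\leq\frac{n-2}{t}+(n-1)\,\kappa^2\,t\,.
\end{equation}
\end{Lem}

\begin{proof}
Add a constant so that $\phi(y)=t$. Then $\phi\leq d_S$ near $y$, so
\begin{equation}\label{e:length}
 \phi(w)\leq\text{ the length of any curve from $S$ to $w$}
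\end{equation}
for $w$ near $y$. Let $\gamma:[0,t]\to M$ be a unit speed minimizing geodesic from $x$ to $y$. By \eqref{e:length} and the first variation formula, $\nabla\phi(y)=\gamma'(t)$. Applying \eqref{e:length} to $\gamma$ and its extension gives $\Hess_\phi(\gamma',\gamma')\leq 0$ at $y$.

We first find $k$ directions where the Hessian is small. For $\xi\in T_xM$, let $V_\xi$ be the parallel field along $\gamma$ with $V_\xi(0)=\xi$. Let $\mathcal{L}(\xi)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}V_\xi(s)$. Define a smooth function near $x$ by
\begin{equation}
 h(\exp_x\xi)=\phi\left(\exp_yV_\xi(t)\right)-\mathcal{L}(\xi)\,.
\end{equation}
Then $h(x)=0$, and $h\leq 0$ on $S$ near $x$ by \eqref{e:length}. The first and second variation formulas give $\nabla h(x)=\gamma'(0)$ and, for unit $\xi\perp\gamma'(0)$,
\begin{equation}\label{e:second}
 \Hess_h(\xi,\xi)=\Hess_\phi(V_\xi(t),V_\xi(t))+\int_0^t\sec(\gamma',V_\xi)\,ds\,.
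\end{equation}

For each $\lambda>0$, the restriction of $h+\lambda\,h^2$ to $S$ also has a local maximum at $x$. Minimality gives a $k$-plane $P_\lambda$ with
\begin{equation}
 \Tr_{P_\lambda}\Hess_h+2\,\lambda\,\left|\operatorname{proj}_{P_\lambda}\gamma'(0)\right|^2\leq 0\,.
\end{equation}
Along a sequence $\lambda\to\infty$, these planes converge to a $k$-plane $P\perp\gamma'(0)$ with $\Tr_P\Hess_h\leq 0$. Summing \eqref{e:second} over an orthonormal basis of $P$, we see that its parallel translate $P'\subset T_yM$ satisfies
\begin{equation}\label{e:saddle}
 \Tr_{P'}\Hess_\phi\leq k\,\kappa^2\,t\,.
\end{equation}
If $k=n-1$, then we are done.

If $k\leq n-2$, then \eqref{e:saddle} gives a unit vector $e\perp\gamma'(t)$ with $\Hess_\phi(e,e)\leq\kappa^2\,t$. Let $e_1,\dots,e_{n-2}$ be parallel orthonormal fields along $\gamma$ that are orthogonal to $\gamma'(t)$ and $e$ at $y$. Use \eqref{e:length} for the variations of $\gamma$ by $(s/t)\,e_i$, which fix $x$. Since $\Ric_{n-2}\geq-(n-2)\,\kappa^2$, we get
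\begin{equation}
 \sum_i\Hess_\phi(e_i,e_i)\leq\frac{n-2}{t}-\int_0^t\frac{s^2}{t^2}\,\sum_i\sec(\gamma',e_i)\,ds\leq(n-2)\left(\frac1t+\kappa^2\,t\right)\,.
\end{equation}
Adding the contributions of $e$ and $\gamma'$ completes the proof.
\end{proof}

\subsection{Minimal sets at conical scales}

We now compare $d_S$ with the Green's function.

\begin{Pro}\label{p:nominimal}
There is $\delta_0=\delta_0(n,v)>0$ so that the following hold whenever $\rho$ is $\delta_0$-conical and $S\subset\{u\leq 8\rho\}$ is compact:
\begin{enumerate}
\item If $S$ is $k$-minimal at each of its points, then $S$ is empty.
\item If $S$ is $k$-minimal at each of its points with $u>\rho$, then $S\subset\{u<2\rho\}$.
\end{enumerate}
\end{Pro}

\begin{proof}
Set $\Lambda_1=\max\{\Lambda^2,\Lambda/c_*\}$. We will choose $L\geq 200\,\Lambda_1$ large and then $\eta$ small, both in terms of $n$ and $v$.

Apply Lemma \ref{l:conical} with $4L$ and $\eta\,\Lambda^{-n}$. Then replace $g$ by $(c/\rho)^2g$ and $u$ by $u/\rho$. This preserves the equation for $\Delta u$ in \eqref{e:flux} and the notion of minimality. If $\delta_0$ is small enough, then we now have $\rho=1$ and $\Ric_k\geq-k\,\eta^2$, as well as
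\begin{equation}\label{e:norm}
 d\leq\Lambda_1\,u\,,\qquad
 \int_{u\leq 4L}\left|\,|\nabla u|^2-1\right|\leq\eta\,,\qquad
 |\nabla u|\leq 1+\eta\ \text{ on }\{\tfrac12\leq u\leq 4L\}\,.
\end{equation}
The volume bounds in \eqref{e:std} still hold for $r\leq 1$. We argue by contradiction, in three steps.

\vskip2mm
\noindent{\bf Step 1: Moving out from a point.} We claim that, for each $q$ with $1\leq u(q)\leq 8$, there is $y_0$ with
\begin{equation}\label{e:ray}
 |u(y_0)-u(q)-L|\leq\tfrac1{10}\qquad\text{and}\qquad d(q,y_0)\leq L+\tfrac1{10}\,.
\end{equation}
Let $U=B_{1/100}(q)$, so that $|u-u(q)|\leq 1/50$ on $U$. Let $\Phi_s$ be the flow of $\nabla u$. Along this flow, $u$ is nondecreasing and grows at rate at most two. Hence $\Phi_s(U)$ stays in $\{\frac12\leq u\leq 4L\}$ for $0\leq s\leq L$. Since $\Delta u\geq 0$, the Jacobian of $\Phi_s$ is at least one. Therefore
\begin{equation}
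 \int_U\int_0^L\left|\,|\nabla u|^2-1\right|(\Phi_s(z))\,ds\,dz\leq L\,\eta\,.
\end{equation}
It follows that some $z\in U$ satisfies
\begin{equation}
 |u(\Phi_L(z))-u(z)-L|\leq 100^n\,\Lambda\,L\,\eta\,.
\end{equation}
We also have $d(z,\Phi_L(z))\leq(1+\eta)\,L$. Thus $y_0=\Phi_L(z)$ satisfies \eqref{e:ray} when $\eta$ is small.

\vskip2mm
\noindent{\bf Step 2: Finding a point of contact.} Set $w=u-d_S$. Suppose that $L/2\leq u(y)\leq 2L$, let $x\in S$ be closest to $y$, and put $m=\max\{u(x),1\}$. A minimizing geodesic from $x$ to $y$ contains an arc that crosses $\{m\leq u\leq u(y)\}$ and stays in this set. By \eqref{e:norm}, we get $u(y)-m\leq(1+\eta)\,d_S(y)$. For small $\eta$, this implies
\begin{equation}\label{e:upper}
 w(y)\leq\max\{u(x),1\}+\tfrac1{10}\leq 9\,.
\end{equation}

If (2) fails, take $q\in S$ with $u(q)\geq 2$. Then \eqref{e:ray} gives $w(y_0)\geq 9/5$. If (1) fails, take any $q$ with $u(q)=1$. Then $d_S(q)\leq 9\,\Lambda_1$ by \eqref{e:norm}, so \eqref{e:ray} gives $w(y_0)\geq-9\,\Lambda_1$.

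In either case, set $R=u(y_0)\in[L,L+9]$ and
\begin{equation}
 \psi(s)=s-80\,\Lambda_1\,\frac{(s-R)^2}{L^2}\,.
\end{equation}
Consider $\psi(u)-d_S$ on the compact shell $\{|u-R|\leq L/2\}$, where $L/2\leq u\leq 2L$. At $y_0$, this function equals $w(y_0)\geq-9\,\Lambda_1$. Where $|u-R|=L/2$, it is at most $9-20\,\Lambda_1<-9\,\Lambda_1$ by \eqref{e:upper}. Thus it attains its maximum at an interior point $y$, and $w(y)\geq w(y_0)$.

Let $x\in S$ be closest to $y$. In case (1), $S$ is $k$-minimal at $x$ by assumption. In case (2), we have $w(y)\geq 9/5$, so \eqref{e:upper} forces $u(x)>1$. Hence $S$ is $k$-minimal at $x$ in this case too. In both cases, $t=d_S(y)$ satisfies
\begin{equation}\label{e:t}
 u(y)-9\leq t\leq u(y)+9\,\Lambda_1\leq 3L\,.
\end{equation}

\vskip2mm
\noindent{\bf Step 3: Comparing Laplacians.} We apply Lemma \ref{l:comp} to $\phi=\psi(u)$ at $y$. On the shell,
\begin{equation}
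 |\psi'-1|\leq\frac{80\,\Lambda_1}{L}\leq\frac12\qquad\text{and}\qquad\psi''=-\frac{160\,\Lambda_1}{L^2}\,.
\end{equation}
The first conclusion of the lemma gives $|\nabla u|=1/\psi'$ at $y$. Using \eqref{e:flux}, we find at $y$ that
\begin{equation}
 \Delta\phi=\frac{n-1}{u\,\psi'}+\frac{\psi''}{(\psi')^2}\geq\frac{n-1}{u}-\frac{C(n)\,\Lambda_1}{L^2}\,.
\end{equation}
The second conclusion and \eqref{e:t} give
\begin{equation}
 \Delta\phi\leq\frac{n-2}{u}+\frac{C(n)}{L^2}+3\,n\,\eta^2\,L\,.
\end{equation}
Since $u(y)\leq 2L$, these two inequalities imply
\begin{equation}
 \frac{1}{2L}\leq\frac{C(n)\,\Lambda_1}{L^2}+3\,n\,\eta^2\,L\,.
\end{equation}
This is false if we first take $L$ large and then take $\eta$ small.
\end{proof}

\begin{Cor}\label{c:onescale}
If $\rho$ is $\delta_0$-conical, then there is a smooth function $f$ that is strictly $k$-convex on $\{u\leq 8\rho\}$, negative on $\{u\leq\rho\}$, and positive on $\{2\rho\leq u\leq 8\rho\}$.
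\end{Cor}

\begin{proof}
Use Lemma \ref{l:hull} twice with $K=\{u\leq 8\rho\}$. First take $E=\emptyset$. Then $S=\emptyset$ by part (1) of Proposition \ref{p:nominimal}, so some $f'$ is strictly $k$-convex on all of $K$.

Next take $E=\{u\leq\rho\}$. By part (2), $S$ misses $T=\{2\rho\leq u\leq 8\rho\}$. This gives a function $f''$ that is $k$-convex on $K$, vanishes on $E$, and, after scaling, is at least $2$ on $T$. Take $f=f''+\epsilon\,f'-1$ with $\epsilon>0$ small.
\end{proof}

\section{Convex functions and topology}

In this section we join the functions from consecutive conical scales into one Morse function, and then prove the results stated in the introduction.

\vskip2mm
Set $\rho_j=4^j\rho$. Throughout the next two subsections, we assume that $\rho_j$ is $\delta_0$-conical for each integer $0\leq j\leq N$. We allow $N=\infty$ in case (E), and then $\{u\leq 8\rho_N\}$ means $M$.

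\subsection{Joining the scales}

\begin{Pro}\label{p:glue}
There is a strictly $k$-convex Morse function $F$ on a neighborhood of $\{u\leq 8\rho_N\}$, with regular values $c_j$ satisfying $c_{j+1}>c_j+\frac12$, so that
\begin{equation}\label{e:levels}
 F<c_j\ \text{ on }\{u\leq\rho_j\}\qquad\text{and}\qquad F>c_j\ \text{ on }\{2\rho_j\leq u\leq 8\rho_N\}\,.
\end{equation}
\end{Pro}

\begin{proof}
Let $f_j$ be given by Corollary \ref{c:onescale} at the scale $\rho_j$, and let $K_j=\{u\leq 8\rho_j\}$. Start with $F_0=f_0$ and $c_0=0$.

Suppose that $F_j$ has been defined near $K_j$, is strictly $k$-convex, and satisfies \eqref{e:levels} with $j$ in place of $N$. Put
\begin{equation}
 c_{j+1}=1+\max_{K_j}F_j\qquad\text{and}\qquad h=c_{j+1}+a\,f_{j+1}\,.
\end{equation}
Here $a>0$ is so large that $h<F_j-1$ on $\{u\leq\rho_{j+1}\}$. Since $8\rho_j=2\rho_{j+1}$, we have $h>F_j+1$ near $\{u=8\rho_j\}$.

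Fix a smooth convex $\chi$ with $\chi(s)=0$ for $s\leq-1$ and $\chi(s)=s$ for $s\geq 1$. Define $F_{j+1}=F_j+\chi(h-F_j)$ on $K_j$, and $F_{j+1}=h$ outside $K_j$. The two definitions agree near $\{u=8\rho_j\}$. On $K_j$, we have $0\leq\chi'\leq 1$ and
\begin{equation}
 \Hess_{F_{j+1}}=(1-\chi')\,\Hess_{F_j}+\chi'\,\Hess_h+\chi''\,d(h-F_j)\otimes d(h-F_j)\,.
\end{equation}
So $F_{j+1}$ is strictly $k$-convex near $K_{j+1}$. It equals $F_j$ on $\{u\leq\rho_{j+1}\}$, is at least $F_j$ on $K_j$, and exceeds $c_{j+1}$ on $\{2\rho_{j+1}\leq u\leq 8\rho_{j+1}\}$. This completes the inductive step.

If $N=\infty$, then the $F_j$ are eventually constant in $j$ on each compact set, and we take their limit. Finally, all of the required inequalities are strict. They are therefore preserved when we approximate by a Morse function in the strong $C^2$ topology and move each $c_j$ slightly to a regular value.
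\end{proof}

Let $\Omega_j$ be the component of $\{F\leq c_j\}\cap\{u\leq 8\rho_N\}$ that contains $p$. By \eqref{e:std} and \eqref{e:levels}, this is a compact domain with smooth boundary, and
\begin{equation}\label{e:omega}
 B_{\rho_j/\Lambda}(p)\subset\Omega_j\subset B_{2\Lambda\rho_j}(p)\,.
\end{equation}
Every critical point of $F$ has index at most $k-1$.

\subsection{The case $k\leq 2$}

Here the only possible topology comes from $1$-handles. We remove these with Anderson's volume argument, \cite{A}.

\begin{Lem}\label{l:disc}
There is $N_0=N_0(n,v)$ so that, if $k\leq 2$ and $j+N_0\leq N$, then $\Omega_j$ is diffeomorphic to a closed ball.
\end{Lem}

\begin{proof}
Write $\Omega'=\Omega_{j+N_0}$. Only handles of index $0$ and $1$ occur. Hence $\pi_1(\Omega')$ is free, and $\pi_1(\Omega_j)\to\pi_1(\Omega')$ is injective. Set $r=2\Lambda\rho_j$ and $R=\rho_{j+N_0}/\Lambda$, so that $R/r=4^{N_0}/(2\Lambda^2)$. For large $N_0$, \eqref{e:omega} gives
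\begin{equation}
 \Omega_j\subset B_r(p)\subset B_R(p)\subset\Omega'\,.
\end{equation}
The group $\pi_1(B_r(p),p)$ is generated by loops of length at most $3r$, as one sees by subdividing a loop and joining the division points to $p$. We will show that each such loop $\sigma$ is trivial in $\Omega'$.

If not, then $\sigma$ has infinite order in the free group $\pi_1(\Omega')$. Let $\tilde p$ be a lift of $p$ to the universal cover of $\Omega'$. Lift to $\tilde p$ the minimizing geodesics from $p$ to the points of $B_{R/4}(p)$ outside the cut locus. Their endpoints form a set $Z\subset B_{R/4}(\tilde p)$ that projects injectively and has volume at least $(R/4)^n/\Lambda$. The translates $\sigma^iZ$, for $0\leq i\leq R/(12r)$, are disjoint and lie in $B_{R/2}(\tilde p)$. This ball stays away from the boundary of the cover, and $\kappa R\leq 1$, so its volume is at most $C(n)\,R^n$. Thus $R/r\leq C(n)\,\Lambda$, which is false for large $N_0$.

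We conclude that the injective map $\pi_1(\Omega_j)\to\pi_1(\Omega')$ is trivial, so $\Omega_j$ is simply connected. Its $0$- and $1$-handles therefore form a tree. This makes $\Omega_j$ a boundary connected sum of balls, and hence a ball.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:local}]
We are in case (L). Set $\Theta=4^{N_0}\,\delta_0^{-2}$, and fix an integer $m_0\geq C_1/\delta_0$. Choose $r_0$ so that $4^{N_0}\,\Theta^{m_0}\Lambda\,r_0\leq\delta_0^2\,\ell$. For $r\leq r_0$, consider the scales $\rho=\Theta^m\Lambda\,r$ with $0\leq m\leq m_0$. The corresponding shells
\begin{equation}
 \left\{\delta_0\,\rho<u<4^{N_0}\rho/\delta_0\right\}
\end{equation}
are disjoint and lie in $\{u<\ell/(4\Lambda)\}$. By Lemma \ref{l:mono}, the integral of $u^{-n}|B|^2$ over one of them is at most $\delta_0$. For that $\rho$, all of $\rho_0,\dots,\rho_{N_0}$ are $\delta_0$-conical.

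Apply Proposition \ref{p:glue} with $N=N_0$, and take $\Omega=\Omega_0$. By \eqref{e:omega}, we have $B_r(p)\subset\Omega\subset B_{Cr}(p)$ with $C=2\,\Lambda^2\,\Theta^{m_0}$. The last claim is Lemma \ref{l:disc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:finite}]
Volume comparison bounds the volume of every unit ball from below in terms of $n$, $v$ and $D$. By Theorem \ref{t:local}, every ball $B_r(p)$ with $r\leq r_0$ is then contractible in $B_{Cr}(p)$, where $r_0$ and $C$ are the same for the whole class. The class is also precompact in the Gromov--Hausdorff topology, since the Ricci curvature and diameter are uniformly controlled.

A precompact class of closed $n$-manifolds with a common local contractibility function contains finitely many homotopy types, \cite{Pe}. For $n\geq 4$, it contains finitely many homeomorphism types, \cite{GPW}, \cite{F}. For $n\geq 5$, a closed topological $n$-manifold has only finitely many smooth structures up to diffeomorphism, \cite{KS}.
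\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
We are in case (E), so Lemma \ref{l:mono} bounds the integral of $u^{-n}|B|^2$ over all of $M$. Hence every sufficiently large scale is $\delta_0$-conical, and Proposition \ref{p:glue} applies with $N=\infty$. Since $c_j\to\infty$, it follows from \eqref{e:levels} that $F$ is proper and bounded below. Morse theory gives the claim about the homotopy type.

Suppose that $k\leq 2$. By Lemma \ref{l:disc} and \eqref{e:omega}, the $\Omega_j$ are smooth closed balls that exhaust $M$, and each lies in the interior of the next. By the disc theorem, \cite{Pa}, any diffeomorphism from $\Omega_j$ onto the Euclidean ball of radius $j+1$ extends to one from $\Omega_{j+1}$ onto the ball of radius $j+2$. The union of these maps is a diffeomorphism from $M$ to $\RR^n$.
\end{proof}

\section{Examples}\label{s:examples}

We close with examples that show the role of the hypotheses.

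\begin{Exa}
A lower bound for $\Ric_2$ gives no lower bound for the sectional curvature, even with control on volume and diameter. For $T>0$, consider the algebraic curvature operator
\begin{equation}
 \mathcal{R}_1=T\left(3\,\operatorname{Id}-4\,(e_1\wedge e_2)\otimes(e_1\wedge e_2)\right)\,.
\end{equation}
It has $\sec(e_1,e_2)=-T$. If $\nu,e,e'$ are orthonormal, then so are $\nu\wedge e$ and $\nu\wedge e'$, and therefore $\Ric_2\geq 6T-4T>0$.

Let $g$ have positive sectional curvature, with curvature operator $\mathcal{R}_0$ at a point $x$. In normal coordinates at $x$, there is a symmetric tensor $h$ with homogeneous quadratic coefficients so that $g+h$ has curvature $\mathcal{R}_1$ at $x$. Let $r$ be the distance to $x$. Choose $0\leq\chi\leq 1$ that is one for $r\leq\epsilon^2$, vanishes for $r\geq\epsilon$, and satisfies
\begin{equation}
 r\,|\nabla\chi|+r^2\,|\nabla^2\chi|\leq C/|\log\epsilon|\,.
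\end{equation}
As $\epsilon\to 0$, the metric $g+\chi\,h$ converges to $g$ in $C^1$. Its curvature on $B_\epsilon(x)$ is $(1-\chi)\,\mathcal{R}_0+\chi\,\mathcal{R}_1+o(1)$, so it has $\Ric_2>0$ for small $\epsilon$.

Starting from the round sphere, we get metrics in a single class from Corollary \ref{c:finite} with arbitrarily negative sectional curvatures. We can also start from one sheet of a rotationally symmetric two-sheeted hyperboloid and repeat the construction at a divergent sequence of points. This gives a metric as in Theorem \ref{t:global}, with $k=2$, whose sectional curvature is unbounded below.
\end{Exa}

\begin{Exa}
The volume hypotheses cannot be dropped. The product $\Sp^k\times\RR^{n-k}$ has nonnegative sectional curvature and nonzero homology in degree $k$. Shrinking the first factor shows that the constants in Theorem \ref{t:local} must depend on $v$. The lens spaces of curvature one show the same for Corollary \ref{c:finite}.
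\end{Exa}

\begin{Exa}
The bound $k-1$ in Theorem \ref{t:global} cannot be lowered in general. Calabi's metric on the canonical bundle of $\mathbf{CP}^{m-1}$, \cite{Ca}, is Ricci flat with Euclidean volume growth. Here $n=2m$ and $k=n-1$, and the zero section is nontrivial in homology of degree $k-1$. For $m=2$, this is the Eguchi--Hanson metric, which has $\Ric_3=0$ and is not contractible.

Likewise, Perelman's metrics on connected sums of $\mathbf{CP}^2$, \cite{P}, have $\Ric_3>0$, uniform bounds on volume and diameter, and arbitrarily large second Betti number. So in dimension four, $\Ric_2$ cannot be replaced by $\Ric_3$ in Corollary \ref{c:finite}. We do not know whether this replacement is possible in large dimensions.
\end{Exa}

\end{document}
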